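\documentclass[12pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\mbb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\psp}{\vspace{0.35cm}}
\begin{document}
\baselineskip=17pt

\begin{center}{\Large \bf Complex Tarski Monster Lie Algebras}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct an infinite-dimensional complex Lie algebra that is generated by any two linearly independent elements. It keeps this property under every extension of the base field.
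\end{abstract}

\section{Introduction}

A {\it Tarski monster} is an infinite-dimensional Lie algebra ${\cal G}$ such that
$$\langle a,b\rangle={\cal G}\qquad\mbox{for all linearly independent }a,b\in{\cal G},\eqno(1.1)$$
where angle brackets denote the generated subalgebra. Thus its nonzero proper subalgebras are one-dimensional. Such an algebra is simple and satisfies both chain conditions on subalgebras. We call ${\cal G}$ {\it absolute} if (1.1) remains true after every extension of the base field.

Groups with the analogous property were constructed by Ol'shanskii [O]. The existence of Lie algebras satisfying (1.1) is recorded as an open question by Zusmanovich [Z]. Chain conditions in Lie algebras have been studied by Amayo and Stewart [AS], and recently by Mathieu [M]. The basic infinite-dimensional simple examples in [M] are the algebras of vector fields on affine curves, which satisfy the ascending chain condition on subalgebras but not the descending one. Our purpose is to construct an absolute Tarski monster over every algebraically closed field of characteristic 0 and infinite transcendence degree, in particular over $\mbb{C}$. Positive characteristic is not considered.

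Over an uncountable field, the pairs in (1.1) cannot be listed and treated one at a time. The same difficulty occurs for nil algebras (cf.\ [BY]). At each step we shall therefore impose finitely many relations that deal with a whole Grassmannian of planes. The algebras used at these steps lie in formal deformations of semidirect products
$$Q\ltimes \Lie(\Om),\eqno(1.2)$$
where $Q$ is an Engel Lie algebra and $\Lie(\Om)$ is the free Lie algebra on a $Q$-module $\Om$. Relations whose constant terms freely generate a submodule of $\Om$ preserve flatness. This is a case of the strongly free, or inert, relations of Anick [A] and Halperin and Lemaire [HL]. To produce them, we enlarge $Q$ by substitutions of Magnus type, whose first-order terms are Fox derivatives [F].

Vector spaces are over $\mbb{Q}$ unless another field is indicated, and a subscript $\kappa$ means extension of scalars to $\kappa$. We regard $\Lie(M)$ as a subspace of the tensor algebra $T(M)$, call the tensor degree the {\it length}, and write $\gamma_j$ for the part of length at least $j$. Elements or rows over an enveloping algebra are {\it left independent} if they freely generate a left module. We write $\Ind_S^QN=U(Q)\ot_{U(S)}N$ and often use the tensor identity
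$$\Ind_S^Q(N\ot M)\cong(\Ind_S^QN)\ot M,\qquad b\ot(n\ot m)\mapsto b(n\ot m),\eqno(1.3)$$
for an $S$-module $N$ and a $Q$-module $M$.

Section 2 gives an Engel Lie algebra with many left independent elements in its enveloping algebra. The modules $\Om$ are studied in Section 3 and the deformations of (1.2) in Section 4. The monsters are constructed in Section 5.

\section{Engel Algebras}

In this section, we construct the algebra from which the successive $Q$ in (1.2) are built. Counting the coefficients of a generic power goes back to Golod [G], and killing relations inside periodic blocks is an idea from [LS] and [BY]. For group algebras, the passage from expansion to injective matrices, and then to failure of the Ore condition, is due to Bartholdi and Kielak [B].
\psp

{\bf Lemma 2.1}. {\it Let $\mf g$ be a positively graded Lie algebra. If an $n\times m$ matrix over $U(\mf g)$ defines an injective map $Y^n\to Y^m$ for some nonzero right module $Y$, then its rows are left independent.}

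{\it Proof}. Consider the terms of lowest degree in the second factor of the diagonal module $Y\ot U(\mf g)$. They show that the matrix is injective on this module, which is free and nonzero. $\Box$
\psp

Let $W$ have a basis $\{y_{ij}\mid 1\le i\le5,\ j=1,2\}$ and put $T=T(W)$. A graded right $T$-module $N$ {\it expands at} $j$ if
$$\dim\ker(N'\ot W\to N_j)<2\dim N'\qquad\mbox{for all }0\ne N'\subset N_{j-1}.\eqno(2.1)$$
This property passes to finite direct sums: intersect $N'$ with one summand and project it to the other.
\psp

{\bf Lemma 2.2}. {\it For $i,e\geq1$, let $\xi_{i,e}$ be a square matrix with entries in $T_1+\cdots+T_{C_i}$, whose size is polynomially bounded in $e$ for each $i$. There is a nonzero graded quotient $N$ of the right module $T$ which expands at every $j\geq 1$ and, for each $i$, is annihilated by the entries of $\xi_{i,e}^{\,e}$ for some $e$.}

{\it Proof}. We construct successive quotients $N^{(0)}=T,N^{(1)},\ldots$ that expand everywhere. Each is described by a periodic set of disjoint intervals $(a,b]$ of positive integers, called {\it blocks}, none of which crosses a multiple of the period. A block carries a graded quotient $Y$ of $T/T_{>b-a}$, also repeated periodically, and
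$$N_j=N_a\ot Y_{j-a}\ \mbox{ if }j\in(a,b],\qquad N_j=N_{j-1}\ot W\ \mbox{ if $j$ lies in no block}.\eqno(2.2)$$
In the second case $j$ is called {\it free}. The blocks of $N^{(i)}$ will have density at most $\sum_{h=1}^i2^{-h-3}<1/8$.

Let $N=N^{(i-1)}$. Take a large multiple $\ell$ of its period and set $p=2^{i+3}\ell$, $e=2p$ and $\xi=\xi_{i,e}$. Let $E\subset T_\ell$ be spanned by the components of degree $\ell$ of all $u\eta v$, where $u,v$ are words of length less than $C_i$ and $\eta$ is an entry of some $\xi^j$ with $0\le j\le\ell$. Its dimension is polynomially bounded in $\ell$. Expand an entry of $\xi^e$ into products of $e$ homogeneous factors, and collect the factors lying entirely in the positions $a+1,\ldots,a+\ell$. This shows that
$$\mbox{each of its components of degree at least $a+\ell$ lies in }T_aET.\eqno(2.3)$$

Put $c_0=1$, and put $c_j=c_{j-1}/2$ if $j$ is free and $c_j=10c_{j-1}$ otherwise. Give a subspace $K_j\subset N_j$ the {\it cost} $c_j\dim K_j$. A subspace of $N_b=N_a\ot Y_{b-a}$ lies in $K_a\ot Y_{b-a}$ for some $K_a$ of no greater cost, since $\dim Y_{b-a}\le10^{b-a}$. So generators can be moved from the end of a block to its beginning. Since $c_\ell\le(10/2^7)^{\ell/8}$, the image of $E$ has cost less than 1 for large $\ell$.

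Consider the submodules $K$ of $N/N_{>\ell}$ that contain the image of $E$ and are generated by subspaces $K_j$, with $j$ free or zero, of total cost less than 1. Choose one of maximal dimension, and let $Y$ be the quotient. Then $K_0=0$. By (2.2), $Y$ expands at the positions in blocks. Suppose that (2.1) fails for some $N'\subset Y_{j-1}$ with $j$ free. The kernel in (2.1) lies in the image of $K_j$. If we add a lift of $N'$ to the generators, we can therefore discard $2\dim N'$ generators from $K_j$. After moving the new generators through blocks if necessary, we obtain a larger submodule at no greater cost, which is impossible. So $Y$ expands at $1,\ldots,\ell$.

Define $N^{(i)}$ by making each $(hp,hp+\ell]$, $h\geq0$, a single block carrying $Y$. Any $e$ consecutive positions contain such a block, so (2.3) shows that the entries of $\xi^e$ annihilate $N^{(i)}$. The sequence $N^{(i)}$ stabilizes in each degree, and its limit is the required module. $\Box$
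\psp

{\bf Theorem 2.3}. {\it There is a graded Lie algebra $P$, generated by a finite set $\Sigma$ of elements of degree $1$, with the following properties.}

(a) {\it If $D$ is a locally nilpotent derivation of a commutative algebra $R$ and $f\in P\ot R$, then $D+\ad f$ is locally nilpotent on $P\ot R$.}

(b) {\it For some $d_0\geq1$ and all $j\geq1$, the space $U(P)_{jd_0}$ contains $2^j$ left independent elements.}

{\it Proof}. For $C\geq 1$, set $f(t)=\sum u\,\lambda_{u,i}t^i$, where $u$ runs over the words of length $1,\ldots,C$, $0\le i\le C$, and the $\lambda_{u,i}$ are commuting variables. The solutions of
$$X'=Xf(t),\qquad Y'=-f(t)Y,\qquad X(0)=Y(0)=1\eqno(2.4)$$
are the sums of the iterates at 1 of $g\mapsto\int_0^tgf$ and of $g\mapsto-\int_0^tfg$. The coefficients of the $e$th iterate are entries of the $e$th power of a matrix over $T_1+\cdots+T_C$, indexed by the monomials in $\lambda,t$ of degree at most $(C+2)e$. Apply Lemma 2.2 to these matrices for all $C$. Let $P_0$ be the Lie algebra generated by $W$ in ${\cal A}=T/\mbox{Ann}\,N$, and put $P=P_0\times P_0$.

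By specialization, the solutions of (2.4) are polynomials whenever $f(t)\in({\cal A}_{>0}\ot R)[t]$. For $f,y\in P_0\ot R$, take $f(t)=e^{tD}f$. Differentiation gives $e^{t(D+\ad f)}y=X(e^{tD}y)Y$. This is a polynomial in $t$, which proves (a).

The algebra $U(P)=U(P_0)\ot U(P_0)$ acts on $N\ot N$. Consider the $5\times4$ matrix with rows
$$(y_{i1}\ot1,\ y_{i2}\ot1,\ 1\ot y_{i1},\ 1\ot y_{i2}).\eqno(2.5)$$
If it is not injective, it kills some $0\ne\zeta\in(N_a\ot N_b)^5$. Let $N',N''$ be minimal with $\zeta\in(N'\ot N'')^5$. Contraction with $\zeta$ embeds $(N'')^*$ in $(N')^5$. Each $(\eta_i)$ in the image gives two elements $\sum_i\eta_i\ot y_{ij}$ of the kernel in (2.1). Hence $2\dim N''<2\dim N'$. The opposite inequality follows by symmetry, a contradiction.

By Lemma 2.1, the rows (2.5) are left independent. If any two nonzero homogeneous elements of $U(P)$ had a nonzero common left multiple, Gaussian elimination would make these rows dependent. So there are left independent homogeneous elements $h,h'$. The words of length $j$ in $hh'$ and $h'h$ give (b). $\Box$

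\section{Good Modules}

In this section, we describe a class of modules that survives the addition of our relations.

Let $Q$ be a finitely generated positively graded Lie algebra, $B=U(Q)$, and $\cS$ a finite set of graded subalgebras. The pair $(Q,\cS)$ is {\it admissible} if:
\begin{description}
\item[(A1)] for every commutative algebra $R$ and $a\in Q\ot R$, the operator $\ad a$ is locally nilpotent;
\item[(A2)] each $S\in\cS$ acts locally finitely on $Q/S$;
\item[(A3)] for every field $\kappa$, each subspace of $Q_\kappa$ of dimension at most 2 meets some $S_\kappa$ trivially.
\end{description}
In particular, $\bigcap_{S\in\cS}S=0$. A graded $Q$-module is {\it basic} if, for each $S\in\cS$, it has a finite graded filtration with factors $\Ind_S^QN$, where the $N$ are finitely presented graded $S$-modules. A module, not necessarily graded, is {\it good} if it has a finite filtration with basic factors. A finite-dimensional subspace $E$ of a module $M$ is {\it pure} if $B\ot E\to M$ is injective with good cokernel.

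Finitely generated free modules are good. A {\it nilpotent module} will mean a finite-dimensional module killed by some $B_{\ge c}$. It embeds in a finite-dimensional positively graded module, namely a sum of shifts of $(B/B_{\geq c})^*$. Its tensor product with a good module is good. Since good modules are closed under extensions, we have:
\begin{description}
\item[(P1)] a subspace of a pure subspace is pure;
\item[(P2)] if $E$ is pure in $M'\subset M$ and $M/M'$ is good, then $E$ is pure in $M$;
\item[(P3)] if a surjection with good kernel maps $E$ injectively onto a pure subspace, then $E$ is pure.
\end{description}
If $Q\ltimes\mf n$ is positively graded and $\dim\mf n<\infty$, then $(Q\ltimes\mf n,\cS)$ is admissible, and induction from $Q$ preserves good modules and pure subspaces.
\psp

{\bf Lemma 3.1}. {\it If $M$ is good and $\mf a\subset Q_\kappa$ is a subalgebra of dimension at most $2$, then $M_\kappa^{\ot j}$ is free over $U(\mf a)$ for all $j\geq1$.}

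{\it Proof}. Choose $S$ with $\mf a\cap S_\kappa=0$. Modules induced from $S_\kappa$ are $U(\mf a)$-free by the PBW theorem. Now use (1.3). $\Box$
\psp

{\bf Lemma 3.2}. {\it Let $M$ be good, $0\ne\om\in(M\ot M)_\kappa$, $c\geq1$ and $q_0=2|\cS|$. There are a nilpotent quotient $Z^0$ of $M$ and a homomorphism $\varphi:(Z^0)^{\ot2q_0}\to B/B_{\geq c}$ such that $\varphi(\om^{\ot q_0})$ has nonzero constant term.}

{\it Proof}. We first give $M$ a separated descending filtration with finite-dimensional quotients, compatible with the grading of $B$, for which $G=\mbox{gr}\,M$ is basic. Suppose that a submodule $M'$ has such a filtration and $M/M'$ is basic. Lift finitely many homogeneous generators of $M/M'$ to elements $m_i$, assigning them the same degrees. The defining relations take values in $M'$. Shift the filtration of $M'$ so that each value lies strictly deeper than the degree of its relation. Then $M^{\ge j}=M'^{\ge j}+\sum_iB_{\geq j-\deg m_i}m_i$ has associated graded module $\mbox{gr}\,M'\oplus M/M'$, as required.

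For subalgebras $S,S'$, filter $\Ind_{S'}^QN$ by the $S$-submodules generated by its PBW filtration. By the PBW theorem, the factors are
$$\Ind_{S\cap S'}^S\big(\Sym^d(Q/(S+S'))\ot N\big).$$
By (1.3), a tensor product of modules induced from $S$ and from $S'$ thus has an exhaustive ascending filtration by modules induced from $S\cap S'$. Put $s=|\cS|$ and use a different member of $\cS$ in each factor of $G^{\ot s}$. We find that $G^{\ot s}$ is free. Hence $G^{\ot2s}$ and $G^{\ot4s}$ are free, and have homogeneous bases because they are bounded below.

Let $y\in G_\kappa^{\ot 2s}$ be the initial form of $\om^{\ot s}$. Write $\check b$ for the antipode of $b$. The map $b\ot b'\mapsto\check bb'$ vanishes on $Q(B\ot B)$, and $B_\kappa$ is a domain. Applying this map to a nonzero coordinate of $y$, we get $y\ot y\notin QG_\kappa^{\ot4s}$. So $y\ot y$ has a nonzero coefficient at a basis vector of its own degree $j$. Lifting the basis identifies $M^{\ot4s}$ modulo filtration $j+c$ with $G^{\ot 4s}$ modulo degrees $\geq j+c$. Projection to that basis vector gives $\varphi$, with $Z^0=M/M^{\geq i}$ for large $i$. $\Box$
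\psp

The next lemma makes a subspace pure by tensoring with a finite-dimensional module. Let $Q_1=Q\ltimes\mf n$ with $\dim\mf n<\infty$ as above, and $B_1=U(Q_1)$. Given $c$, put
$$v_q=1^{\ot q}\in\big(B_1/(B_1)_{\geq c}\big)^{\ot q},\qquad C_q=B_1v_q.\eqno(3.1)$$

{\bf Lemma 3.3}. {\it Let $E_0$ be a finite-dimensional subspace of a good $Q$-module $M$, and let $M_1=\Ind_Q^{Q_1}M=U(\mf n)\ot M$. There is a $c$ such that, for every finite-dimensional $E\subset U(\mf n)\ot E_0$, the subspace $E\ot v_q$ is pure in $M_1\ot C_q$ for all large $q$.}

{\it Proof}. Enlarge $E_0$ so that it induces a graded subspace in each basic factor of $M$. By (P1), we may take $E=U_d\ot E_0$, where $U_d$ is a term of the PBW filtration of $U(\mf n)$. The snake lemma then reduces the proof to the case where $M$ is basic and $E_0$ is graded.

Fix $S\in\cS$. Call a graded subspace ${\cal D}\ni1$ of $B$ a {\it box} if it is a subcoalgebra and a $U(S)$-subbimodule, is stable under the antipode, and has finite-dimensional image in $B/BS$. By (A2), every finite subset of $B$ lies in a box $(\mbb{Q}+W')^jU(S)$, where $W'\supset S$ is a graded $S$-submodule of $Q$ with $\dim W'/S<\infty$. For $S$-modules $N,Y$, the formula $bn\ot y=\sum b_{(1)}(n\ot\check b_{(2)}y)$ and its mirror image give
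$$\Ind({\cal D}N\ot Y)=\Ind(N\ot {\cal D}Y)\quad\mbox{inside }\Ind N\ot\Ind Y.\eqno(3.2)$$
If $N$ is finitely presented, so is ${\cal D}N$. Indeed, take $Y=\mbb{Q}$ in (3.2) and use that $B$ is free over $U(S)$.

Let $\Ind N_1,\ldots,\Ind N_r$ be the factors of the filtration of $M$ for $S$, the last being a quotient of $M$. There is a graded $S$-submodule $M^0\supset E_0$ whose induced factors are ${\cal D}_iN_i$ for some boxes ${\cal D}_i$. To see this, choose ${\cal D}_rN_r$ containing the image of $E_0$ and lift finitely many homogeneous generators of it. The values of their defining relations, and the errors in expressing $E_0$ through them, span a finite-dimensional subspace of the preceding filtration term. Apply induction on $r$ to that subspace.

The $S$-submodule $M_1^0=U_d\ot M^0$ of $M_1$ contains $E$. Its factors are ${\cal D}_i^+N_i$, where ${\cal D}_i^+=U_d{\cal D}_i$ is a box in $B_1$. Choose $c$ greater than all degrees in $\mf n$ and in the images of the ${\cal D}_i$ in $B/BS$, for every $S$. This choice does not depend on $d$. For large $j$, the image of each ${\cal D}_i^+$ in $B_1/B_1S=U(\mf n)\ot B/BS$ injects into
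$$V_S=B_1/\big(B_1S+B_1Q_{\geq c}+(B_1)_{\geq j}\big).$$
Let $v=\bigotimes_S1\in\bigotimes_SV_S$ and $V=B_1v$. We show that $E\ot v$ is pure in $M_1\ot V$.

Fix $S$ again, put $Y=U(S)v$, and now induce from $S$ to $Q_1$. Since $1\in V_S$ is $S$-invariant, (1.3) shows that $\Ind Y\to V$ is injective on each ${\cal D}_i^+Y$. By (3.2), the natural map
$$\Ind(M_1^0\ot Y)\longrightarrow M_1\ot V\eqno(3.3)$$
induces on the factors the inclusions $\Ind(N_i\ot {\cal D}_i^+Y)\to\Ind(N_i\ot V)$. Hence (3.3) is injective. Moreover, $(M_1\ot V)/B_1(E\ot v)$ is filtered by the modules induced from
$$(M_1^0\ot Y)/U(S)(E\ot v)\qquad\mbox{and}\qquad N_i\ot(V/{\cal D}_i^+Y).$$
These are graded and finitely presented. As $S$ is arbitrary, the quotient is basic.

Let $K$ be the kernel of $B_1\ot E\to M_1\ot V$, $b\ot m\mapsto b(m\ot v)$. By the injectivity of (3.3), $K$ is generated by $K\cap(U(S)\ot E)$. It is therefore stable under $b\ot m\mapsto\sum\chi(b_{(1)})b_{(2)}\ot m$ for each functional $\chi$ on $B_1/B_1S$ with $\chi(1)=0$. On PBW symbols this operator is differentiation along $\chi|_{Q_1}$. These restrictions span $Q_1^*$ as $S$ varies, because $\bigcap S=0$. So a nonzero element of $K$ of least PBW degree would lie in $1\ot E$, which is impossible. Thus $K=0$.

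Finally, the graded dual of $U(Q_1/Q_{\geq c})$ is a polynomial algebra generated by functionals supported in degrees less than $c$. Hence every functional on it supported in degrees less than $q$ is a matrix coefficient of $v_q$. Consequently $\mbox{Ann}\,v_q\subset B_1Q_{\geq c}+(B_1)_{\geq q}$. For large $q$ we get a surjection $C_q\to V$ with $v_q\mapsto v$, and (P3) applies. $\Box$
\psp

{\bf Lemma 3.4}. {\it Let $Y$ be a finite-dimensional graded $Q$-module, $n\geq1$, and}
$$J=\{1,\ldots,5\}\times\{1,\ldots,\dim\Sym^nY\}\times\Sigma.\eqno(3.4)$$
{\it For $j\in J$, let $Z_j$ be a finite-dimensional positively graded $Q$-module with graded submodule $\Sym^nY$. There are an admissible pair $(Q\ltimes\mf p,\cS')$ and $Q$-homomorphisms $Z_j\to\mf p$ with the following properties.}

(a) {\it Induction from $Q$ to $Q\ltimes\mf p$ preserves good modules.}

(b) {\it Let $b(q)$ be polynomially bounded. For each large multiple $q$ of $3nd_0$, there are $b(q)$ homogeneous noncommutative polynomials $g_\nu$ of degree $q/n$, in variables indexed by $J$, as follows. Map $V'=\bigoplus_\nu\Sym^qY$ to $U(\mf p)$ by sending $\om^q$ in the $\nu$th summand to the value of $g_\nu$ at the images of the elements $\om^n\in Z_j$. Then, for every good $Q$-module $M$, the resulting map}
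$$\Ind_Q^{Q\ltimes\mf p}(V'\ot M)\longrightarrow U(\mf p)\ot M=\Ind_Q^{Q\ltimes\mf p}M\eqno(3.5)$$
{\it is injective with good cokernel.}

{\it Proof}. For $1\le l\le5$, let $R_l=\Sym(\bigoplus_{i,p}Z_{(l,i,p)})$. Send $z\in Z_{(l,i,p)}$ to $p\ot z\in P\ot R_l$. Let $\mf p_l$ be the Lie algebra generated by these elements, with the grading and the $Q$-action inherited from $R_l$. Put $\mf p=\prod_l\mf p_l$ and $A=U(\mf p)$. For a two-element subset $\tau$ of $\{1,\ldots,5\}$, set
$$\mf p_\tau=\prod_{l\in\tau}\mf p_l,\qquad \mf p^\tau=\prod_{l\notin\tau}\mf p_l.$$
Let $\cS'$ consist of all $S\ltimes\mf p^\tau$. Theorem 2.3(a) gives (A1), and (A2) holds because $Q$ acts locally finitely on $\mf p$. For a subspace $\mf a$ as in (A3), choose $S$ meeting its projection to $Q_\kappa$ trivially, and $\tau$ such that $\mf a\cap\mf p_\kappa$ projects injectively to $(\mf p_\tau)_\kappa$. This gives (A3). Assertion (a) follows by induction in stages.

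Let $\{\chi_i\}$ be a basis of $(\Sym^nY)^*$, and extend $\chi_i$ linearly to each $Z_{(l,i,p)}$. This gives algebra homomorphisms $R_l\to\mbb{Q}$ and $\mf p_l\to P$. Put $m=q/3n$. Choose sequences $\mu=(i_1,\ldots,i_m)$ for which the functions $\chi^\mu(\om)=\prod_a\chi_{i_a}(\om^n)$ form a basis of the forms of degree $q/3$ on $Y$. Their number is polynomially bounded. So, for large $q$, Theorem 2.3(b) provides left independent elements $h_{\nu,\tau,\mu}\in U(P)_m$.

Write these as combinations of words in $\Sigma$. In each word of $h_{\nu,\tau,\mu}$, replace the letter $p$ in position $a$ by the variable $(l,i_a,p)$, and then sum over $\mu$. Call the result $g_{\nu,\tau,l}$. Evaluation at the elements $\om^n$ defines a graded $Q$-homomorphism $\Sym^{q/3}Y\to U(\mf p_l)$. Its composite with $U(\mf p_l)\to U(P)$ is
$$\om^{q/3}\longmapsto\sum_\mu\chi^\mu(\om)\,h_{\nu,\tau,\mu}.$$
By Lemma 2.1, for fixed $l$, bases of all these copies of $\Sym^{q/3}Y$ have jointly left independent images in $U(\mf p_l)$. Let $V_{\tau,l}$ be the sum of the images over $\nu$, and define
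$$g_\nu=\sum_\tau\ \prod_{l\notin\tau}g_{\nu,\tau,l}.\eqno(3.6)$$

Fix $\tau$ and let $I$ be the left ideal of $A$ generated by the $V_{\tau',l}$ with $\tau'\ne\tau$ and $l\notin\tau$. Since $|\tau\cup\tau'|<5$, every summand of (3.6) except the $\tau$th takes values in $I$. The $\tau$th summand embeds $V'$ in $\bigotimes_{l\notin\tau}V_{\tau,l}$. Denote its image by $V_\tau$. Left independence in each factor shows that $A\ot V_\tau\to A/I$ is injective. Hence $A\ot V'\to A$ is injective, so is (3.5), and we have an exact sequence
$$0\to I\to A/AV'\to A/(I+AV_\tau)\to0.\eqno(3.7)$$

Each end of (3.7) has the form $U(\mf p_\tau)\ot N'$ for a graded $(Q\ltimes\mf p^\tau)$-module $N'$. This $N'$ is presented by modules $U(\mf p^\tau)\ot Z$ with $Z$ a finite-dimensional graded $Q$-module. For $I$, the relations just say that its generators from different factors commute. If $N$ is a finitely presented graded $S$-module, then (1.3) gives
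$$\big(U(\mf p_\tau)\ot N'\big)\ot\Ind_S^QN\cong\Ind_{S\ltimes\mf p^\tau}^{Q\ltimes\mf p}(N'\ot N),$$
where $\mf p$ acts trivially on $\Ind_S^QN$, and $N'\ot N$ is finitely presented. Thus the cokernel $(A/AV')\ot M$ of (3.5) is basic when $M$ is basic, and good when $M$ is good. $\Box$

\section{Models}

In this section, we define the deformations of (1.2) and two operations on them.

Put $O=\mbb{Q}[[\hbar]]$ and $K=\mbb{Q}((\hbar))$. For an admissible pair $(Q,\cS)$, form the free product
$${\cal F}=Q*\Lie(z_1,z_2)=Q\ltimes\Lie(Bz_1\oplus Bz_2).$$
A derivation into a left module is a linear map satisfying $d[a,b]=a\,db-b\,da$. There is a unique derivation of ${\cal F}$ that vanishes on $Q$ and has prescribed values at $z_1,z_2$. Take $\xi_1,\xi_2\in Q[\hbar]$ and an integer $\ve\geq1$, and put
$$x_j=\xi_j+\hbar^\ve z_j\qquad(j=1,2).\eqno(4.1)$$
Let $D:{\cal F}[[\hbar]]\to U({\cal F})[[\hbar]]$ be the continuous derivation with $D(Q)=0$ and $Dz_j=x_j$. These data, together with finitely many $\rho_i\in{\cal F}[[\hbar]]$, form a {\it model} if:
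\begin{description}
\item[(M1)] the constant terms $\Phi_i$ of the $\rho_i$ are left independent elements of $Bz_1\oplus Bz_2$, and $\Om=(Bz_1\oplus Bz_2)/\sum_iB\Phi_i$ is good;
\item[(M2)] $\xi_1(0)$, $\xi_2(0)$ and their bracket are linearly independent;
\item[(M3)] each $D\rho_i$ lies in the closed two-sided ideal generated by all the $\rho_j$.
\end{description}
Let $\cL$ be the quotient of ${\cal F}[[\hbar]]$ by the closed ideal generated by the $\rho_i$.
\psp

{\bf Lemma 4.1}. {\it The $O$-module $\cL$ is torsion-free and separated, and $\cL/\hbar\cL=Q\ltimes\Lie(\Om)$.}

{\it Proof}. Identify $\Om$ with a linear complement of $\sum B\Phi_i$. Let $\beta$ run over the products of a basis element of $T(\Om)$ with a basis element of $B$. By Lazard elimination, the ideal $I$ of ${\cal F}$ generated by the $\Phi_i$ is the free Lie algebra on the elements $\beta\cdot\Phi_i$, where the dot is the adjoint action. Moreover, $U({\cal F})=\sum U(I)\beta$.

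The continuous homomorphism $I[[\hbar]]\to{\cal F}[[\hbar]]$ given by $\beta\cdot\Phi_i\mapsto\beta\cdot\rho_i$ is the inclusion modulo $\hbar$. Its image $\tilde I$ is therefore closed, with quotient isomorphic to $({\cal F}/I)[[\hbar]]$ as an $O$-module. By successive approximation, $\sum U(\tilde I)\beta$ is dense in $U({\cal F})[[\hbar]]$. Hence $U({\cal F})\cdot\rho_i\subset\tilde I$, and $\tilde I$ is the closed ideal generated by the $\rho_i$. $\Box$
\psp

Denote by $L$ the $K$-subalgebra of $\cL[\hbar^{-1}]$ generated by $x_1,x_2$. If $V\subset L$ is finite-dimensional, then $V\cap\cL$ is a free $O$-module of rank $\dim V$, since $K$ is complete, and its reduction embeds in $\cL/\hbar\cL$. We denote reductions by bars. By (M3), $D$ descends to a derivation from $\cL$ to its completed enveloping algebra, which is torsion-free by the PBW theorem. From (4.1) we get
$$Da=\hbar^\ve a\qquad\mbox{for }a\in L\cap\cL.\eqno(4.2)$$

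{\bf Adding relations}. Suppose that the reductions of $r_1,\ldots,r_m\in L\cap\cL$ form a basis of a pure subspace of $\Om$. Lift the $r_i$ to ${\cal F}[[\hbar]]$ with constant terms in $Bz_1\oplus Bz_2$, and add the lifts to the $\rho_i$. Purity gives (M1) and (4.2) gives (M3). So we obtain a model in which all $r_i$ vanish.
\psp

{\bf Substitution}. Let $Q'=Q\ltimes\mf a$ belong to an admissible pair for which induction from $Q$ preserves good modules. Let $\theta:\Om\to\mf a$ be a $Q$-homomorphism. Fix $Q$ and substitute
$$\hbar\mapsto\hbar'^{\,2},\qquad z_j\mapsto\theta(z_j)+\hbar'z_j.\eqno(4.3)$$
The image of $x_j$ has the form (4.1), with $\ve'=2\ve+1$ and the same $\xi_j(0)$. The image of $\rho_i$ is $\hbar'\rho_i'$, where $\rho_i'$ has constant term $\Phi_i$. If $s$ denotes (4.3), then $D's=\hbar'sD$, as one checks on generators. So the $\rho_i'$ define a model over $Q'$ with $\Om'=U(\mf a)\ot\Om$, and (4.3) gives a homomorphism $\cL\to\cL'$ preserving $x_1,x_2$.

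Extend $\theta$ to a Lie homomorphism $\Lie(\Om)\to\mf a$, and define $\partial:\Lie(\Om)\to\Om'$ by
$$\partial y=1\ot y\ \ (y\in\Om),\qquad\partial[y,y']=\theta(y)\partial y'-\theta(y')\partial y.$$
An element of $\cL$ with reduction $y\in\Lie(\Om)$ has image with reduction $\theta(y)$. If $\theta(y)=0$, then that image divided by $\hbar'$ has reduction $\partial y$.
\psp

The next lemma shows that no plane of $L$ can stay in the $Q$-part of (1.2). Let $K'\supset K$ have a real absolute value extending the $\hbar$-adic one, with valuation ring $O'$ and residue field $\kappa$.
\psp

{\bf Lemma 4.2}. {\it For every plane $H\subset L\ot_KK'$, there are two elements of $\langle H\rangle\cap(\cL\ot_OO')$ whose reductions are linearly independent elements of $\Lie(\Om)_\kappa$.}

{\it Proof}. We first observe that every two-dimensional subalgebra of $(Q\ltimes\Lie(\Om))_\kappa$ lies in $Q_\kappa$. Take a basis $\xi+u,\ \xi'+u'$ with $\xi,\xi'\in Q_\kappa$. We can arrange that either $u'=0$ or the components of greatest length of $u,u'$ are independent. In the second case the bracket has a component longer than both, which is impossible. In the first case $\xi'\ne0$ and $[\xi',u]\in\kappa u$, so $u=0$ by Lemma 3.1.

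Choose a basis $a,b$ of $H$ in $(L\cap\cL)\ot_OO'$ with independent reductions, and put $\mf h=\langle\bar a,\bar b\rangle$. We are done if the ideal $\mf h\cap\Lie(\Om)_\kappa$ of $\mf h$ has dimension at least 2. By the observation, it does not have dimension 1. If it is zero, then $\mf h$ embeds in $Q_\kappa$. By (A1), each element of $\mf h$ then lies in a two-dimensional subalgebra. So we may assume that $\bar a,\bar b\in Q_\kappa$.

Put $b_k=(\ad a)^kb$. Suppose that, for some $n\geq0$, the $b_k$ are eventually divisible by $\hbar^n$ but are never divisible by $\hbar^{n+1}$. By (A1), for large $k$ the element $\hbar^{-n}b_k$ is, modulo $\hbar$, a nonzero element of $\Lie(\Om)\ot O'/\hbar O'$. Write it as $\pi y$, where $\pi\in O'$ and $\bar y\ne0$. Then $|\pi|>|\hbar|$, so $\bar y\in\Lie(\Om)_\kappa$. By Lemma 3.1, $y$ and $[a,y]$ are as required.

Otherwise $b_k\equiv0$ modulo $\hbar^{\ve+1}$ for some $k$. We derive a contradiction. Let ${\cal U}$ be the enveloping algebra of $\cL/\hbar^{\ve+1}\cL$ over $O/\hbar^{\ve+1}O$. Let $d$ be the derivation with $d(Q)=0$ and $dz_j=e_j$, and set
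$$X=({\cal U}e_1\oplus{\cal U}e_2)\Big/\sum_i{\cal U}\,d\rho_i.$$
Modulo $\hbar$, the rows $d\rho_i$ become the $\Phi_i$, which are left independent. Hence $X$ is free over $O/\hbar^{\ve+1}O$, and $X/\hbar X=\bigoplus_{j\geq1}\Om^{\ot j}$ as a $Q$-module. The derivation $d$ descends to $\cL\to X$. By (M3), $e_j\mapsto x_j$ defines a map $\delta:X\to{\cal U}$ with $\delta d=D$. Its image lies in the augmentation ideal.

The maximal ideal of $O'/\hbar^{\ve+1}O'$ is nil. So $\hbar$ and the coordinates of $a,b$ lie in an Artinian local subring $R$. Extend $X$ and ${\cal U}$ to $R$, and consider the complex $X\to X^2\to X$ given by
$$\zeta\mapsto(a\zeta,b\zeta),\qquad(\eta,\eta')\mapsto a^k\eta'-\sum_{j<k}a^{k-1-j}b_j\eta.\eqno(4.4)$$
It is exact in the middle over the residue field of $R$. Indeed, let $j$ be maximal with $\bar b_j\ne0$. Then $\bar a$ and $\bar b_j$ commute. They are independent, because for $j>0$ a relation $\bar b_j\in\kappa\bar a$ would give $\ad\bar b_{j-1}$ a nonzero eigenvalue. By Lemma 3.1, the reduced module is free over the polynomial ring in $\bar a,\bar b_j$. For a cycle $(\eta,\eta')$, the element $\bar b_j\eta$ is divisible by $\bar a$, and hence so is $\eta$. After subtracting a boundary we have $\eta=0$, and then $\eta'=0$.

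Filtering by the powers of the maximal ideal, we see that (4.4) is exact in the middle over $R$. Since $db_k=0$, the pair $(da,db)$ is a cycle, and so $da=a\zeta$ for some $\zeta$. Now (4.2) gives $a(\hbar^\ve-\delta\zeta)=0$. Left multiplication by $a$ is injective on ${\cal U}$, because it is so over the residue field. Thus $\hbar^\ve=\delta\zeta$. Taking augmentations gives $\hbar^\ve=0$ in $R$, which is false. $\Box$

\section{Monsters}

We can now prove our main result.
\psp

{\bf Theorem 5.1}. {\it There is an absolute Tarski monster over some countable field $\mbb{F}_0$ of characteristic $0$. Consequently there is one over every algebraically closed field of characteristic $0$ and infinite transcendence degree. In particular, there is an infinite-dimensional simple complex Lie algebra all of whose nonzero proper subalgebras are one-dimensional.}
\psp

{\it Proof}. Fix a model and a finite-dimensional subspace $V\subset L$ with $\dim V\geq2$. In five claims we shall pass to a model in which the image of every plane of $V$, over every extension field, generates the algebra. The letters $O$ and $K$ refer to the model fixed now.

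Let $\Gamma$ be the homogeneous coordinate ring over $K$ of the Grassmannian of planes in $V$, with Pl\"ucker coordinates $p_{ij}$ relative to a basis $\{e_j\}$. Call a homogeneous element of $L\ot_K\Gamma$ a {\it section} if its value at each plane $H$, over each extension field, lies in $\langle H\rangle$. We use the same word in later models, replacing $H$ by its image. Sections are closed under brackets and homogeneous $\Gamma$-linear combinations. The values of the sections $\sum_jp_{ij}e_j$ span $H$.

Suppose that $a_1,\ldots,a_b\in\Gamma$ are homogeneous of the same positive degree. Put $\La=O[a_1,\ldots,a_b]$, regraded by $\deg a_i=1$, and $\bar\La=\La/\hbar\La$. Each $\La_t$ is a free $O$-module, of rank polynomially bounded in $t$. A section is {\it integral} if it lies in $(L\cap\cL)\ot_O\La$. A {\it point} will mean a point of $\mbox{Proj}\,\bar\La$, which is quasi-compact.
\psp

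{\bf Claim 1}. We can choose the $a_i$ without a common zero on the Grassmannian, and finitely many integral sections whose reductions lie in $\Lie(\Om)\ot\bar\La$ and span a space of dimension at least 2 at every point.
\psp

Let ${\cal X}$ be the set of multiplicative seminorms on $\Gamma$ that extend the absolute value of $K$ and satisfy $\max|p_{ij}|=1$. It is compact for pointwise convergence by Tychonoff's theorem (cf.\ [Be]). For a finite set, $|\cdot|$ denotes the maximum.

A finite-dimensional subspace of $L$ has an integral basis whose reductions are independent and contain a basis of the intersection of their span with $\Lie(\Om)$. Call the other basis vectors {\it bad}. A coordinate of a tensor is bad if it involves a bad vector.

Each element of ${\cal X}$ determines a plane over the valued field generated by the ratios of the $p_{ij}$. Apply Lemma 4.2 and clear denominators. We get sections $h,h'$ such that, for this seminorm, the bad coordinates of $h\wedge h'$ are smaller than its largest coordinate. This condition is open and does not depend on the chosen basis. By compactness, finitely many tensors $h_\al\wedge h_\al'$ suffice. Multiplying by powers of $\hbar$ and of the various $p_{ij}$, we may assume that all their coordinates lie in $O[p_{ij}]$ and have the same degree $d$.

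Let ${\cal G}_\al$ be the set of coordinates of $h_\al\wedge h'_\al$. Let ${\cal B}_\al$ consist of its bad coordinates and all $\hbar^mp_{ij}^d$. By compactness, for large $m$ there is $\vartheta>1$ such that
$$\max_\al|{\cal G}_\al|/|{\cal B}_\al|\geq\vartheta\qquad\mbox{on }{\cal X}.$$
Choose $e$ with $\vartheta^e|\hbar|^m>1$, and form the product sets ${\cal E}_\al={\cal G}_\al^{\,e}\prod_{\beta\ne\al}{\cal B}_\beta^{\,e}$. Let the $a_i$ be the elements of all the sets ${\cal E}_\al{\cal G}_\al$. We have
$$|{\cal E}_\al{\cal G}_\al|=\Big(\prod_\beta|{\cal B}_\beta|^e\Big)\cdot\big(|{\cal G}_\al|/|{\cal B}_\al|\big)^e|{\cal G}_\al|.\eqno(5.1)$$
The factor after the dot exceeds 1 for some $\al$, and is at most 1 whenever $|{\cal G}_\al|\le|{\cal B}_\al|$. So $\max|a_i|$ is positive, and it is attained only for indices $\al$ with $|{\cal B}_\al|<|{\cal G}_\al|$. Since absolute values extend to all field extensions, the $a_i$ have no common zero.

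Contract $h_\al\wedge h_\al'$ with the coordinate functionals and multiply by the elements of ${\cal E}_\al$. This gives integral sections of degree 1. By (5.1), everywhere on ${\cal X}$ their bad coordinates are smaller than $\max|a_i|$, and some $2\times2$ minor has absolute value $(\max|a_i|)^2$. The local ring of the noetherian domain $\La$ at a point is dominated by a discrete valuation ring. The restriction of this valuation to the ratios $a_i/a_j$ is induced by an element of ${\cal X}$. Thus at every point the reductions of our sections lie in $\Lie(\Om)_\kappa$ and span a space of dimension at least 2.

It follows that their $Q$-components have nilpotent coefficients in $\bar\La$. Hence their commutators of a fixed large length reduce into $\Lie(\Om)\ot\bar\La$. These still span at least two dimensions at every point, since two independent elements of a free Lie algebra freely generate a subalgebra. This proves Claim 1.
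\psp

{\bf Claim 2}. After a substitution with $Q_1=Q\ltimes\mf n$, $\dim\mf n<\infty$, there are finitely many integral sections $u_\al,w_\al$ such that
$$\bar u_\al\in\mf n\ot\bar\La,\qquad\bar w_\al\in U(\mf n)\ot E_0\ot\bar\La,$$
where $E_0\subset\Om$ is finite-dimensional, and at each point both are nonzero for some $\al$.
\psp

Choose $E_0$ so that the reductions in Claim 1 lie in $\Lie(E_0)\ot\bar\La$. The filtration in the proof of Lemma 3.2 gives a nilpotent quotient of $\Om$ into which $E_0$ injects. Embed it in a finite-dimensional positively graded module $Z$. Write $\theta_j,\partial_j$ for the maps of Section 4 associated with $\Om\to\Lie(Z)/\gamma_j$.

At a given point, choose sections $u,v$ from Claim 1 with independent values, and put $w=[u,v]$. Let $j$ be the least length occurring in the value of $\bar w$. At this point $\theta_j(\bar u)\ne0$, $\theta_j(\bar w)=0$ and $\partial_j\bar w\ne0$. The last assertion holds because $U(\Lie(Z)/\gamma_j)$ agrees with $T(Z)$ in lengths less than $j$. For $k\geq j$, the element $\theta_j((\ad\bar u)^k\bar w)$ vanishes identically. At the point,
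$$\partial_j\big((\ad\bar u)^k\bar w\big)=\theta_j(\bar u)^k\,\partial_j\bar w\ne0.$$
There is a neighborhood on which $\theta_j(\bar u)$ and $\partial_j((\ad\bar u)^j\bar w)$ are both nonzero. On it the left side is nonzero for every $k\geq j$, since enveloping algebras are domains.

Take a finite cover by such neighborhoods, and let $k$ be the largest of the integers $j$. Substitute with $\mf n=\Lie(Z)/\gamma_k$. The images of the sections $u$, and those of $(\ad u)^kw$ divided by the new parameter, prove Claim 2.
\psp

Put $\Om_1=U(\mf n)\ot\Om$ and $q_0=2|\cS|$, and let $c$ be given by Lemma 3.3 for $E_0$. Set
$$w'_\al=[u_\al,w_\al],\qquad\om_\al=\bar w_\al\ot\bar w_\al'-\bar w_\al'\ot\bar w_\al.$$
The tensor $\om_\al$ is nonzero wherever $\bar u_\al$ and $\bar w_\al$ are. Apply Lemma 3.2 at each point and take a finite cover, repeating indices $\al$ if necessary. We obtain one nilpotent quotient $Z^0$ of $\Om_1$ and homomorphisms
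$$\varphi_\al:(Z^0)^{\ot2q_0}\to B_1/(B_1)_{\geq c}.$$
Let $f_\al\in\bar\La$ be the constant term of $\varphi_\al(\om_\al^{\ot q_0})$. At each point there is an $\al$ for which $\bar u_\al$, $\bar w_\al$ and $f_\al$ are all nonzero.

Let $Z$ now be a finite-dimensional positively graded $Q_1$-module containing $Z^0$, and put $Y=\bigwedge^2Z$. We also write $\om_\al$ for its image in $Y\ot\bar\La$. Choose $k$ so large that the reductions of
$$m_\al=(\ad u_\al)^kw_\al$$
map to zero in $Z\ot\bar\La$. Write $\bar m_\al=\sum_i\epsilon_i\ot\mu_{\al,i}$, where $\{\epsilon_i\}$ is a basis of a finite-dimensional space $E\subset U(\mf n)\ot E_0$. Then
$$\mbox{the elements $f_\al\mu_{\al,i}$ do not all vanish at any point.}\eqno(5.2)$$

{\bf Claim 3}. After two more substitutions, with $Q_2=Q_1\ltimes\mf n'$, $\dim\mf n'<\infty$, and $Q_3=Q_2\ltimes\mf p$ as in Lemma 3.4, there are integral sections $\sigma_{\al,j}$ $(j\in J)$ and $m_\al'$ as follows. The reduction of $\sigma_{\al,j}$ is the image in $\mf p\ot\bar\La$ of $\om_\al^n\in Z_j\ot\bar\La$, and that of $m'_\al$ is $1\ot\bar m_\al$.
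\psp

In $\Lie(a,b)$, the elements $y=[a,b]$ and $y'=[[y,a],[y,b]]$ are $SL_2$-invariant and freely generate a subalgebra. So the space of invariants of bidegree $(n,n)$ has exponentially growing dimension for $4\mid n$. The size of $J$ in (3.4) is polynomially bounded. We can therefore choose $n$ and linearly independent invariants $F_j(a,b)$, $j\in J$, of this bidegree.

A pairing of $2n$ positions defines a $GL(Z)$-homomorphism $Z^{\ot2n}\to\Sym^nY$. By the first fundamental theorem for $SL_2$, the pairings span the invariant functionals on $(\mbb{Q}^2)^{\ot2n}$. Hence suitable linear combinations $\pi_j$ of these homomorphisms satisfy
$$\pi_j(F_i(z,z'))=\delta_{ij}(z\wedge z')^n\qquad\mbox{for }z,z'\in Z.\eqno(5.3)$$

Substitute with $\mf n'=\Lie(Z)/\gamma_{2n}$ and the map $\Om_1\to Z$. After division by the new parameter, $F_j(w_\al,w_\al')$ and $m_\al$ have reductions $\partial F_j(\bar w_\al,\bar w_\al')$ and $1\ot\bar m_\al$ in $\Om_2\ot\bar\La$, where $\Om_2=U(\mf n')\ot\Om_1$. Let $Z'$ be the quotient of the $Q_2$-module $U(\mf n')\ot Z$ by its part of length greater than $2n$. Its part of length $2n$ is the submodule $Z^{\ot2n}$, on which $\mf n'$ acts trivially. Let $Z_j$ be the pushout of $Z^{\ot 2n}\subset Z'$ along $\pi_j$, and apply Lemma 3.4 over $Q_2$. Finally, substitute with
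$$\Om_2\to Z'\to\bigoplus_jZ_j\to\mf p.$$
By (5.3), this map sends $\partial F_j(\bar w_\al,\bar w'_\al)$ to the image of $\om_\al^n\in Z_j\ot\bar\La$. It kills $1\ot\bar m_\al$, so the corresponding section can be divided by the new parameter. This proves Claim 3.
\psp

Let $n_\al$ and $d_\al$ be the $\La$-degrees of $\om_\al$ and $m_\al$. Take a large multiple $q$ of $3nd_0q_0$ and put $e=cq/q_0$, so that $f_\al^e$ has degree $cqn_\al$. By (5.2), the ideal generated by the $f_\al\mu_{\al,i}$ contains some $\bar\La_{t_0}$. Taking powers of this ideal, we find a constant $C$, independent of $q$, such that $t=Cq$ satisfies $t\geq d_\al+cqn_\al$ and
$$\bar\La_t=\sum_{\al,i}f_\al^{\,e}\mu_{\al,i}\,\bar\La_{t-d_\al-cqn_\al}.\eqno(5.4)$$

Let $\iota$ run over the pairs $(a_i,x_j)$. Let $\nu$ run over the triples $(\iota,\al,\pi)$, where $\pi$ belongs to an $O$-basis of $\La_{t-d_\al-qn_\al}$. The number of triples is polynomially bounded in $q$, so Lemma 3.4(b) provides polynomials $g_\nu$. Define integral sections of degree $t$ by
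$$r_\iota=\sum_{\al,\pi}\pi\cdot g_{(\iota,\al,\pi)}\big((\ad\sigma_{\al,j})_{j\in J}\big)(m'_\al).\eqno(5.5)$$

{\bf Claim 4}. For large $q$, the coefficients of all the $\bar r_\iota$ relative to a basis of $\bar\La_t$ form a basis of a pure subspace of $\Om_3=U(\mf p)\ot\Om_2$.
\psp

These coefficients lie in $V'\ot\Om_1$, where $V'=\bigoplus_\nu\Sym^qY$. By (1.3),
$$\Ind_{Q_1}^{Q_3}(V'\ot\Om_1)=\Ind_{Q_2}^{Q_3}(V'\ot\Om_2).$$
By Lemma 3.4, this is a submodule of $\Om_3$ with good quotient. By (P2), it suffices to prove the claim in the $Q_1$-module $V'\ot\Om_1$.

For a functional $\lambda$ on $\bar\La_{t-d_\al}$, let $v_{\iota,\al}(\lambda)\in V'$ have component $\lambda(\pi\om_\al^q)$ in the summand $(\iota,\al,\pi)$ for each $\pi$, and zero in the other summands. Let $V''$ be the submodule generated by all these vectors. For $\lambda\in\bar\La_t^*$, (5.5) gives
$$\lambda(\bar r_\iota)=\sum_{\al,i}v_{\iota,\al}\big(\lambda(\mu_{\al,i}\,\cdot\,)\big)\ot\epsilon_i.\eqno(5.6)$$

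Put $y_\al=\varphi_\al(\om_\al^{\ot q_0})$. Since $(f_\al-y_\al)^c=0$, we have
$$y_\al\sum_{i<c}f_\al^{\,c-1-i}(f_\al-y_\al)^i=f_\al^{\,c}.$$
Compose $\varphi_\al$ with right multiplication by this sum, and take the $(q/q_0)$th tensor power. We obtain a homogeneous $\bar\La$-linear $Q_1$-homomorphism sending $\om_\al^{\ot q}$ to $v\ot f_\al^e$, where $v=v_{q/q_0}$ is as in (3.1). Write it as $\sum_h\psi_h\ot\beta_h$, with $Q_1$-homomorphisms $\psi_h$ defined on $(Z^0)^{\ot2q}$ and $\beta_h\in\bar\La_{(c-1)qn_\al}$. For $\lambda\in\bar\La_{t-d_\al}^*$ and $\beta\in\bar\La_{t-d_\al-cqn_\al}$, we get
$$\sum_h\psi_h\big(\lambda(\beta\beta_h\om_\al^q)\big)=\lambda(f_\al^{\,e}\beta)\,v.$$
Each $\beta\beta_h$ is a linear combination of the $\pi$. So there is a $Q_1$-homomorphism
$$\Psi:V''\to C_{q/q_0}\ot\bigoplus_{\iota,\al}\bar\La^*_{t-d_\al-cqn_\al},\qquad v_{\iota,\al}(\lambda)\mapsto v\ot\lambda(f_\al^{\,e}\,\cdot\,).$$
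Its image is $C_{q/q_0}\ot\Theta$ for a subspace $\Theta$ of the direct sum.

By (5.6), $\Psi\ot1$ sends $\lambda(\bar r_\iota)$ into $v\ot\Theta\ot E$, with components $\lambda(f_\al^e\mu_{\al,i}\,\cdot\,)$ in the summands indexed by $\iota$. By (5.4), these components determine $\lambda$. Hence the coefficients in the claim have linearly independent images. For large $q$, the space $v\ot\Theta\ot E$ is pure in $C_{q/q_0}\ot\Theta\ot\Om_1$ by Lemma 3.3. The modules $\ker\Psi\ot\Om_1$ and $(V'/V'')\ot\Om_1$ are good. Claim 4 now follows from (P1), (P3) and (P2).
\psp

{\bf Claim 5}. After adding relations, we obtain a model in which the image of every plane of $V$, over every extension field, generates a subalgebra containing $x_1$ and $x_2$.
\psp

Let $\hbar_3$ be the current parameter. By Claim 4, we may add as relations the coefficients of
$$r_\iota-\hbar_3\,a_i^{\,t}x_j,\qquad\iota=(a_i,x_j),\eqno(5.7)$$
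relative to an $O$-basis of $\La_t$. In the resulting model, every $a_i^tx_j$ is a section. At any plane $H$, some $a_i$ is nonzero by Claim 1. Hence $x_1,x_2\in\langle H\rangle$, which proves Claim 5.
\psp

To finish, start with the Heisenberg algebra $Q$ on generators $\xi_1,\xi_2$, with $\cS=\{0\}$, $\ve=1$ and no relations. This is a model. Apply Claim 5 repeatedly, taking for $V$ at the $n$th step the span of the commutators of length at most $n$ in $x_1,x_2$. We obtain fields $K_1\subset K_2\subset\cdots$, Lie algebras $L_n$ over $K_n$, and surjections
$$L_n\ot_{K_n}K_{n+1}\to L_{n+1}$$
preserving $x_1,x_2$. Let $L_\infty$ be their direct limit over $K_\infty=\bigcup K_n$. By (M2), the elements $x_1,x_2,[x_1,x_2]$ are independent in each $L_n$, and hence in $L_\infty$.

Over any extension of $K_\infty$, a plane of $L_\infty$ is the image of a plane of one of the spaces $V$. By Claim 5, it generates the whole algebra. Over an algebraically closed field, a finite-dimensional Lie algebra of dimension at least 3 has a proper two-dimensional subalgebra: take $a\neq0$ and an eigenvector of $\ad a$ modulo $a$. Therefore $L_\infty$ is infinite-dimensional.

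The algebra $L_\infty$ has a countable basis. Its structure constants generate a countable field $\mbb{F}_0$ and define an $\mbb{F}_0$-form ${\cal G}$. Let $\mbb{F}$ be any extension of $\mbb{F}_0$, and choose a common extension of $\mbb{F}$ and $K_\infty$ over $\mbb{F}_0$. Two independent elements of ${\cal G}\ot_{\mbb{F}_0}\mbb{F}$ generate the algebra over that common extension, and hence over $\mbb{F}$. So ${\cal G}$ is an absolute Tarski monster. Finally, $\mbb{F}_0$ embeds in every algebraically closed field of characteristic 0 and infinite transcendence degree. $\Box$

\vspace{0.7cm}
\noindent{\Large \bf References}

\begin{description}
\item[{[AS]}] R. K. Amayo and I. Stewart, {\it Infinite-Dimensional Lie Algebras}, Noordhoff, Leyden, 1974.

\item[{[A]}] D. J. Anick, Non-commutative graded algebras and their Hilbert series, {\it J. Algebra} {\bf 78} (1982), 120--140.

\item[{[B]}] L. Bartholdi, Amenability of groups is characterized by Myhill's theorem, with an appendix by D. Kielak, {\it J. Eur. Math. Soc.} {\bf 21} (2019), 3191--3197.

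\item[{[BY]}] J. P. Bell and A. A. Young, On the Kurosh problem for algebras over a general field, arXiv:1102.0362.

\item[{[Be]}] V. G. Berkovich, {\it Spectral Theory and Analytic Geometry over Non-Archimedean Fields}, Amer. Math. Soc., Providence, 1990.

\item[{[F]}] R. H. Fox, Free differential calculus I, {\it Ann. of Math.} {\bf 57} (1953), 547--560.

\item[{[G]}] E. S. Golod, On nil-algebras and finitely approximable $p$-groups, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 28} (1964), 273--276.

\item[{[HL]}] S. Halperin and J.-M. Lemaire, Suites inertes dans les alg\`ebres de Lie gradu\'ees, {\it Math. Scand.} {\bf 61} (1987), 39--67.

\item[{[LS]}] T. H. Lenagan and A. Smoktunowicz, An infinite dimensional affine nil algebra with finite Gelfand-Kirillov dimension, {\it J. Amer. Math. Soc.} {\bf 20} (2007), 989--1001.

\item[{[M]}] O. Mathieu, Weakly Noetherian Lie algebras and the Sierra-Walton conjecture, arXiv:2605.18116.

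\item[{[O]}] A. Yu. Ol'shanskii, An infinite group with subgroups of prime orders, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 44} (1980), 309--321.

\item[{[Z]}] P. Zusmanovich, On Lie $p$-algebras of cohomological dimension one, arXiv:1601.00352.
\end{description}
\end{document}
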